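\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Aut}{\textrm{\textsc{Aut}}}
\newcommand{\Out}{\textrm{\textsc{Out}}}
\newcommand{\Wh}{\textrm{\textsc{Wh}}}
\newcommand{\OWh}{\textrm{\textsc{OWh}}}
\newcommand{\Near}{\textrm{\textsc{Near}}}
\newcommand{\FV}{\mathrm{FV}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\psig}{\mathrm{P}\Sigma}

\begin{document}

\title[Filling functions of $\Wh(G_1\ast\cdots\ast G_n)$]
{Filling functions of the Whitehead\\ automorphism group of a free product}
\author{Claude}
\date{Autonomous unpublished manuscript}

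\begin{abstract}
An estimate on overlapping segments in the Bass--Serre tree of a free
product of three groups is used to measure the cost of filling cycles
in automorphism groups.  In particular, the Whitehead automorphism
group of a free product of four or more groups, when finitely
presented, has at least exponential Dehn function.  Thus, from rank
four on, the pure symmetric and palindromic automorphism groups of free
groups and the automorphism groups of universal Coxeter groups are
neither CAT(0) nor automatic.  We also show that the filling function
for $k$-cycles is exactly $\exp(\ell^{1/k})$ for the automorphism group
of a free product of at least $3k+1$ finite groups, and for $\Aut(F_n)$
and $\Out(F_n)$ when $n\ge 2k+1$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $G=G_1\ast\cdots\ast G_n$ be a free product of non-trivial finitely
generated groups.  By some measures the Whitehead automorphism group
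$\Wh(G)$ resembles the direct product $G^{n-1}$.  When the factors are
cyclic, for instance, Jensen, McCammond and Meier showed that the two
groups have the same Euler characteristic \cite{JMM07}.  In that case
$G^{n-1}$ is non-positively curved, and one would like to know whether
$\Wh(G)$ is as well.  We show that it is not, and that the failure is
visible in many dimensions.  Write $\FV^{k+1}_\Gamma(\ell)$ for the
volume needed to fill $k$-cycles of volume at most $\ell$ in a group
$\Gamma$; precise definitions are given below.

\begin{mainthm}\label{main:wh}
Let $G$ be a free product of $n$ non-trivial finitely generated groups
and let $k\ge1$.  Suppose that either
\begin{enumerate}
\item $\Wh(G)\le\Gamma\le\Sigma\Aut(G)$ and $n\ge 3k+1$, or
\item $\OWh(G)\le\Gamma\le\Sigma\Out(G)$ and $n\ge 3k+2$.
\end{enumerate}
If $\Gamma$ is of type $\FP_{k+1}$, then
\[
\FV^{k+1}_\Gamma(\ell)\succeq\exp(\ell^{1/k})\ .
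\]
If $k=1$ and $\Gamma$ is finitely presented, then its Dehn function is
at least exponential.
\end{mainthm}

CAT(0) groups and automatic groups have at most quadratic Dehn
functions.  So for $n\ge4$ neither class contains the pure symmetric
automorphism group $\psig_n$ of $F_n$ (the McCool group), the loop
braid group on $n$ loops, or $\Aut(W_n)$, where
$W_n=\Z_2\ast\cdots\ast\Z_2$ has $n$ factors.  As far as we know this
was open.  The earlier results are that $\Aut(W_3)$ is a CAT(0) group
\cite{PRW10}, that the natural complexes on which the larger groups act
carry no equivariant CAT(0) metric \cite{Cu15,Ly}, and that these
groups have regular normal forms \cite{GK98,PR10}.

When the factors are finite the lower bound is the exact answer.

\begin{mainthm}\label{main:finite}
Let $G$ be a free product of $n$ non-trivial finite groups, and let
$\Gamma$ be $\Aut(G)$ or $\Out(G)$.  Then
$\FV^{k+1}_\Gamma(\ell)\preceq\exp(\ell^{1/k})$ for all $k\ge1$, and
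\[
\begin{array}{rcll}
\FV^{k+1}_{\Aut(G)}(\ell)&\simeq&\exp(\ell^{1/k})&\mbox{ if }n\ge 3k+1,\\[3pt]
\FV^{k+1}_{\Out(G)}(\ell)&\simeq&\exp(\ell^{1/k})&\mbox{ if }n\ge 3k+2.
\end{array}
\]
The Dehn function of $\Aut(G)$ is exponential for $n\ge4$, and that of
$\Out(G)$ is exponential for $n\ge5$.
\end{mainthm}

The groups in these theorems are the following.

\begin{defn}[Groups of automorphisms]
For $g\in G_i$, let $\alpha_j^g$ be the automorphism that conjugates
$G_j$ by $g$ and fixes the other factors.  These automorphisms, with
$i=j$ allowed, generate the \emph{Whitehead automorphism group}
$\Wh(G)$.  The \emph{symmetric automorphism group} $\Sigma\Aut(G)$
consists of the automorphisms that permute the conjugacy classes of the
factors.  The images of these two groups in $\Out(G)$ are $\OWh(G)$ and
$\Sigma\Out(G)$.  If the factors are finite, then
$\Sigma\Aut(G)=\Aut(G)$ and $\Wh(G)$ has finite index in it.  See
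\cite{MM96} for background.
\end{defn}

The method also applies to the full automorphism group of a free group.
For $n\ge3$ the Dehn functions of $\Aut(F_n)$ and $\Out(F_n)$ are
exponential, by work of Hatcher--Vogtmann \cite{HV96},
Bridson--Vogtmann \cite{BV95,BV12} and Handel--Mosher \cite{HM13}.
Bridson and Vogtmann asked for the isoperimetric functions in higher
dimensions \cite{BV06}.  We determine the homological ones in a range
of dimensions that grows linearly with the rank.

\begin{mainthm}\label{main:free}
Let $\Gamma$ be $\Aut(F_n)$ or $\Out(F_n)$.  Then
$\FV^{k+1}_\Gamma(\ell)\preceq\exp(\ell^{1/k})$ for all $k\ge1$, and
\[
\FV^{k+1}_\Gamma(\ell)\simeq\exp(\ell^{1/k})\qquad\mbox{if }n\ge 2k+1\ .
\]
\end{mainthm}

This is unlike the two classical families.  Mapping class groups have
polynomial filling functions in every dimension \cite{BD19}, and
$\mathrm{SL}_n(\Z)$ has polynomial filling functions for cycles of
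dimension less than $n-2$ \cite{LY21}.

\vspace{10pt}

Several ingredients have earlier sources.  Our cycles are products of
loops modelled on the commutators that Bridson and Vogtmann adapted
from the Epstein--Thurston argument for $\mathrm{SL}_3(\Z)$
\cite{E92,BV95}.  Projecting to the minimal subtree of a free factor is
the idea behind the retractions of \cite{HM13}.  The area of such a
loop is usually computed in a linear representation, which an arbitrary
free product does not supply.  We use instead a form of Whitehead's cut
vertex lemma, in the spirit of \cite{AK11}.  The upper bounds combine
the folding paths of Skora and Guirardel--Levitt \cite{GL07a} with a
discrete version of Papasoglu's proof \cite{Pa20} of Gromov's filling
radius inequality.

Section~\ref{sec:words} contains the combinatorics of words in a free
product of three groups.  In Section~\ref{sec:trees} this is turned
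into a pair of functions on $\Sigma\Out(G)$ that cannot both vary
quickly at the same place.  Section~\ref{sec:folding} recalls filling
functions and proves the upper bound.  The three theorems are proved in
Section~\ref{sec:main}, and palindromic automorphisms are treated in
Section~\ref{sec:pal}.  A reader who wants to see the cycles first may
prefer the order
\[
\mbox{\S1}\Rightarrow\mbox{\S4.1}\Rightarrow\mbox{\S5}\Rightarrow
\mbox{\S3}\Rightarrow\mbox{\S2}\Rightarrow\mbox{\S4.2}\ .
\]

\section{Words and Turns}\label{sec:words}

Throughout this section $\bar Z=A\ast B\ast C$, where $A$, $B$ and $C$
are non-trivial.

\begin{defn}[Types and turns]
An element of $\bar Z$ that is not conjugate into a factor determines a
reduced cyclic word with at least two syllables.  Replacing each
syllable by the name of its factor gives the \emph{type word}, a cyclic
word in the letters $A,B,C$.  A \emph{turn} is a pair of consecutive
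letters in the type word.  Disregarding order there are three kinds of
turn, $AB$, $BC$ and $CA$.  An element \emph{omits} a kind of turn if
it does not occur in its type word.
\end{defn}

For $a\in A$, let $\alpha_a$ conjugate $B$ by $a$ and fix $A$ and $C$.
Permuting the roles cyclically, $\beta_b$ conjugates $C$ by $b\in B$
and $\gamma_c$ conjugates $A$ by $c\in C$.  Each of these three
families is a subgroup of $\Aut(\bar Z)$.

\begin{lem}[Insertion]\label{lem:insert}
Suppose that $w$ omits $AB$ or $CA$, and that $a\neq1$.  Then the type
word of $\alpha_a(w)$ is obtained from that of $w$ by inserting an $A$
into every turn $BC$.  In particular, $\alpha_a(w)$ omits $BC$.  The
cyclically permuted statements hold for $\beta_b$ and $\gamma_c$.
\end{lem}

\begin{proof}
Consider the gap between two cyclically consecutive syllables from
$B\cup C$.  A gap between two $B$-syllables holds a non-trivial element
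of $A$, which is replaced by a conjugate.  A gap between two
$C$-syllables is unchanged.  A gap between a $B$-syllable and a
$C$-syllable is empty, since otherwise $w$ would contain both $AB$ and
$CA$, and it is filled by $a^{\pm1}$.  The resulting word is reduced.
\end{proof}

\begin{cor}\label{cor:omit}
Let $\omega$ be a non-empty product of non-trivial automorphisms
$\alpha_a$, $\beta_b$, $\gamma_c$ in which consecutive terms come from
different families.  Then one kind of turn is omitted by $\omega(w)$
for all words $w$ with two syllables.
\end{cor}

\begin{proof}
A word with two syllables omits two kinds of turn, so it satisfies the
hypothesis of Lemma~\ref{lem:insert} for every family.  The conclusion
of the lemma for one family implies its hypothesis for the other two.
By induction the leftmost term of $\omega$ determines an omitted turn.
\end{proof}

\begin{defn}[Two long words]\label{def:long}
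Fix non-trivial $a\in A$, $b\in B$ and $c\in C$.  Let $\gamma_c'$ be
$\gamma_c$ followed by conjugation of $\bar Z$ by $c^{-1}$, and put
$\beta=\beta_b$ and $\psi=\alpha_a\circ\gamma'_c\circ\beta_b$.  Both
$\beta$ and $\psi$ fix $A$ pointwise.  For $L\ge1$ put
\[
x=ab,\qquad u^+=\psi^L(x),\qquad u^-=\beta\psi^L(x)\ ,
\]
and let $M^\pm$ be the length of the type word of $u^\pm$.
\end{defn}

\begin{lem}[Fibonacci words]\label{lem:fib}
We have $2^L\le M^+\le M^-$.  In the periodic extension of the type
word of $u^+$, any six consecutive turns include both $AB$ and $CA$.
In that of $u^-$, any six consecutive turns include $BC$.
\end{lem}

\begin{proof}
If a type word omits one kind of turn, then every second letter is the
same; call that letter the pivot.  Encode the remaining letters by $0$
and $1$, where the pair $(0,1)$ stands for $(C,B)$, $(A,C)$ or $(B,A)$
according as the pivot is $A$, $B$ or $C$.  The word $x$ has pivot $A$
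and code $1$.

By Lemma~\ref{lem:insert}, applying $\beta_b$ to a word with pivot $A$
leaves each block $AB$ alone and replaces each block $AC$ by $ABCB$.
The new pivot is $B$, and the code changes by the substitution
$0\mapsto01$, $1\mapsto0$.  The same substitution describes $\gamma'_c$
on words with pivot $B$ and $\alpha_a$ on words with pivot $C$.  Hence
$u^+$ and $u^-$ have pivots $A$ and $B$, and their codes arise from $1$
by $3L$ and $3L+1$ substitutions.  The lengths of the codes are
Fibonacci numbers, which gives the inequalities.

After one substitution a cyclic code contains no $11$, and so after two
it contains no $000$.  Thus any three consecutive letters of either
code include both $0$ and $1$, and six consecutive turns involve at
least three such letters.
\end{proof}

\section{Tripods and Projections}\label{sec:trees}

In order to treat free groups at the same time, we now allow
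\[
G=G_1\ast\cdots\ast G_n\ast F_r\ ,
\]
and we write $\Sigma\Out(G)$ for the group of outer automorphisms that
permute the conjugacy classes of the $G_i$.

\begin{defn}[$G$-trees]
A \emph{$G$-tree} is a simplicial tree with a minimal action of $G$,
without inversions and with trivial edge stabilizers, whose non-trivial
vertex stabilizers are exactly the conjugates of the $G_i$.  Vertices
of valence two with trivial stabilizer are always erased, and
equivariantly isomorphic trees are identified.  A \emph{collapse} is an
equivariant map between $G$-trees that shrinks each component of an
invariant subforest to a point.  Collapsing makes the set of $G$-trees
a poset, whose geometric realization $K(G)$ is the \emph{spine}.  The
group $\Sigma\Out(G)$ acts on $K(G)$: the tree $\Phi T$ is $T$ with $g$
acting as $\Phi^{-1}(g)$.
\end{defn}

\begin{thm}[\cite{CV86}, {\cite[Corollary~4.4]{GL07a}},
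{\cite[Theorem~6.1]{GL07b}}]\label{thm:spine}
The spine $K(G)$ is contractible.  In particular, any two $G$-trees are
joined by a finite sequence of collapses and their inverses.
\end{thm}

\subsection{Tripods}

Return to $\bar Z=A\ast B\ast C$.  The quotient of a $\bar Z$-tree is
either a tripod with the three factors at its ends, or a path with one
of them in the middle.  We speak of \emph{tripod trees} and \emph{path
trees}.  Let $V$ be the set of conjugates of $A$, $B$ and $C$.  In any
$\bar Z$-tree we identify an element of $V$ with the vertex it fixes.

Two elements of $V$ are \emph{adjacent} in $T$ if no element of $V$
lies strictly between them.  Let $d_T$ be the graph metric on $V$
defined by adjacency.  If a tripod tree $T$ collapses to a path tree
$T'$, then
\begin{equation}\label{eq:bilip}
d_T\le d_{T'}\le 2d_T\ .
\end{equation}

Let $T_0$ be the tripod tree in which $A$, $B$ and $C$ themselves are
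pairwise adjacent, and give its edges length $1/2$.  A geodesic in
$T_0$ makes a turn of one of the three kinds at each trivalent vertex
with trivial stabilizer.  The turns along the axis of an element are
those of its type word, repeated periodically.  We also use the fact
that if two non-trivial elements fix different vertices, then the axis
of their product contains the segment between these vertices.

\begin{defn}[Two coordinates]
Let $v_A\in V$ be the vertex fixed by $A$.  Each of $u^\pm$ is the
product of $a$ with a conjugate of an element of $B$, so its axis in
$T_0$ contains $v_A$.  Hence $\sigma^\pm=[v_A,u^\pm v_A]$ is a segment
of that axis, of length $M^\pm$.  For $v\in V$, let
$f^\pm(v)\in[0,M^\pm]$ be the distance from $v_A$ to the point of
$\sigma^\pm$ closest to $v$.
\end{defn}

The next estimate drives all of our lower bounds.  Its constant depends
on neither $L$ nor the tree.

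\begin{prop}[The overlap estimate]\label{prop:overlap}
For every $\bar Z$-tree $T$ there is a sign $\epsilon$ such that
\[
|f^\epsilon(v)-f^\epsilon(w)|\le 7\,d_T(v,w)\qquad\mbox{for all }v,w\in V\ .
\]
\end{prop}

\begin{proof}
By \eqref{eq:bilip} we may assume that $T$ is a tripod tree.  The
tripod trees that have a collapse in common with $\omega T_0$ are the
trees $\omega\alpha_{a'}T_0$, $\omega\beta_{b'}T_0$ and
$\omega\gamma_{c'}T_0$, with $a'\in A$, $b'\in B$ and $c'\in C$.  So
Theorem~\ref{thm:spine} gives $T=\omega T_0$, where $\omega$ is either
trivial or as in Corollary~\ref{cor:omit}.

It suffices to consider a pair $v,w$ that is adjacent in $T$.  The
number $|f^\pm(v)-f^\pm(w)|$ is the length of $[v,w]\cap\sigma^\pm$ in
$T_0$.  If $\omega$ is trivial this is at most $1$.  Otherwise, up to
translation, $v$ and $w$ are two of $\omega(A)$, $\omega(B)$ and
$\omega(C)$.  The segment $[v,w]\subset T_0$ then lies on the axis of
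$\omega(yy')$, for non-trivial $y,y'$ in different factors.  By
Corollary~\ref{cor:omit}, one kind of turn is omitted by all these
segments.  If it is $BC$ take $\epsilon=-$, and otherwise take
$\epsilon=+$.  An overlap of length at least $7$ with $\sigma^\epsilon$
would contain six consecutive turns, and by Lemma~\ref{lem:fib} one of
them would be of the omitted kind.
\end{proof}

\subsection{Projections}

\begin{defn}[Blocks]\label{def:block}
A \emph{block} is a subgroup $Z\le G$ of one of two kinds.
\begin{enumerate}
\item $Z$ is the free product of three of the $G_i$.  We put
$\bar Z=Z$.
\item $Z\cong F_2$ is generated by two elements of a basis of $F_r$.
We regard $Z$ as the subgroup of words of even length in
$\bar Z=\Z_2\ast\Z_2\ast\Z_2$.
\end{enumerate}
In both cases $Z$ contains $x$ and is preserved by $\beta$ and $\psi$.
\end{defn}

In the second case, $\bar Z$ is the preimage in $\Aut(F_2)$ of the
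center of $\Out(F_2)$, so every automorphism of $Z$ extends to
$\bar Z$.  Restricting a tripod tree or a path tree to $Z$ gives a tree
whose quotient is a theta graph or a rose, respectively.  Since
$\Aut(F_2)$ is transitive on the trees of each of these two shapes,
every such tree is the restriction of a unique $\bar Z$-tree.  Each of
its edges has an element of $V$ as its midpoint.

Given a $G$-tree $T$, let $T_Z$ be the minimal $Z$-invariant subtree.
In the second case $T_Z/Z$ may be a barbell, and we then collapse the
lifts of its separating edge.  In all cases we obtain a tree $\bar T$
that can be viewed as a $\bar Z$-tree.  A \emph{natural edge} of
$\bar T$ is an edge for its structure as a $Z$-tree.  Every closed
natural edge contains an element of $V$.

Call a hyperbolic element $h\in G$ \emph{escaping} if its attracting
end is not an end of $T_Z$.  The rays from $T_Z$ to that end then leave
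$T_Z$ at a single point.  Let $p(T,h)$ be the image of this point in
$\bar T$, and let $\Near(T,h)$ be the set of elements of $V$ that lie
on a closed natural edge containing $p(T,h)$.  This set is non-empty,
and its $d_{\bar T}$-diameter is at most $4$.

\begin{lem}\label{lem:collapse}
Let $\pi\colon T\to T'$ be a collapse of $G$-trees.  Then $h$ is
escaping for $T$ if and only if it is escaping for $T'$, and in that
case
\[
\Near(T,h)\subset\Near(T',h)\ .
\]
Moreover, $d_{\bar T}\le d_{\bar T'}\le 2d_{\bar T}$.
\end{lem}

\begin{proof}
The map $\pi$ has connected point preimages.  It sends $T_Z$ onto
$T'_Z$ and the axis of $h$ onto the axis of $h$.  An edge outside $T_Z$
that is not collapsed maps to an edge outside $T'_Z$.  This proves the
first claim, and shows that the induced map $\bar T\to\bar T'$ sends
$p(T,h)$ to $p(T',h)$.  The induced map sends each natural edge either
to a point or onto a natural edge, which gives the inclusion.  Finally,
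as $\bar Z$-trees, either $\bar T$ and $\bar T'$ are equal or the first
is a tripod tree collapsing to the second, and \eqref{eq:bilip}
applies.
\end{proof}

\begin{cor}\label{cor:slow}
Fix a $G$-tree $\TT$, a block $Z$ and two escaping elements $h^\pm$.
For each $\Phi\in\Sigma\Out(G)$ choose
$v^\pm(\Phi)\in\Near(\Phi\TT,h^\pm)$, and put
\[
F^\pm(\Phi)=f^\pm(v^\pm(\Phi))\in[0,M^\pm]\ .
\]
For every finite set $S\subset\Sigma\Out(G)$ there is a constant $D$,
independent of $L$, such that on each translate $\Phi S$ at least one
of $F^+$ and $F^-$ varies by at most $D$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:spine} there is an $m$ such that, for each
$s\in S$, the trees $\TT$ and $s\TT$ are joined by at most $m$
collapses and inverse collapses.  The same is then true of
$T=\Phi\TT$ and $\Phi s\TT$.  By Lemma~\ref{lem:collapse}, consecutive
sets $\Near(\cdot,h^\pm)$ along such a sequence meet, and each has
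$d_{\bar T}$-diameter at most $4\cdot2^m$.  Hence
\[
d_{\bar T}\big(v^\pm(\Phi),v^\pm(\Phi s)\big)\le 4(m+1)2^m\ .
\]
Now apply Proposition~\ref{prop:overlap} to $\bar T$.
\end{proof}

\section{Dehn, Skora, Guirardel and Levitt}\label{sec:folding}

\subsection{Filling functions}

Let $\Gamma$ be of type $\FP_{k+1}$.  Choose a free resolution $C_*$ of
$\Z$ over $\Z\Gamma$ that is finitely generated through degree $k+1$.
A choice of bases gives each $C_i$ an invariant $\ell^1$-norm, and
\[
\FV^{k+1}_\Gamma(\ell)=\sup_{z}\ \min\{\|c\| : \partial c=z\}\ ,
\]
where $z$ ranges over the $k$-cycles with $\|z\|\le\ell$.  We write
$f\preceq g$ if $f(\ell)\le C\,g(C\ell+C)+C\ell+C$ for some constant
$C$, and $f\simeq g$ if also $g\preceq f$.

Up to $\simeq$ these functions, like the Dehn function, are
quasi-isometry invariants of groups of type $F_\infty$.  They can be
computed in any contractible complex on which the group acts properly
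and cocompactly, and they do not increase on passing to a retract.  See
\cite{AWP99,Yo11}.

\subsection{Folding}

For the rest of this section, $G=G_1\ast\cdots\ast G_n\ast F_r$ has
$n\ge1$ and all the $G_i$ are finite.  Then $K=K(G)$ is locally finite,
and $\Out(G)$ acts on it properly and cocompactly.  We write $d_Y$ for
the edge-counting metric on a $G$-tree $Y$.  By cocompactness there is
a constant $\kappa$ such that every collapse $Y\to Y'$ satisfies
$d_Y\le\kappa(d_{Y'}+1)$ on pairs of vertices of $Y$.

\begin{defn}[Size]
Fix a $G$-tree all of whose vertices have non-trivial stabilizer, and
call its translates \emph{sources}.  The vertices of a source $R$ can
be viewed as vertices of any $G$-tree $Y$.  The \emph{size} $\nu(R,Y)$
is the largest $d_Y$-distance between the endpoints of an edge of $R$.
\end{defn}

For sources $R$ and $R'$ we have
\begin{equation}\label{eq:size}
\nu(R,Y)\le(2\kappa)^{\mathrm{dist}_K(R,Y)}\quad\mbox{and}\quad
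\nu(R,Y)\le\nu(R,R')\,\nu(R',Y)\ .
\end{equation}

Now give the edges of $Y$ invariant positive lengths.  There is a
unique equivariant map $f\colon R\to Y$ that is linear on edges, and we
metrize $R$ so that $f$ is isometric on each edge.  For $t\ge0$,
declare $y\sim_t y'$ if $f(y)=f(y')$ and $f([y,y'])$ lies in the closed
ball of radius $t$ about $f(y)$.  Let $Y_t=R/\!\sim_t$.  The following
is the deformation of Skora, as developed in \cite[\S\S3--4]{GL07a}.
(It is used with sources of this kind in \cite{GGH}.)

\begin{thm}\label{thm:skora}
Each $Y_t$ is a metric $G$-tree, and it depends continuously on $Y$ and
$t$ as a point of the outer space of $G$.
\end{thm}

Here outer space is the union of the open cones obtained by varying the
edge lengths of $G$-trees.  Since the $G_i$ are finite, its standard
topologies agree \cite[Proposition~5.4]{GL07b}.  The tree $Y_0$ is $R$.
The bounded backtracking lemma \cite[Lemma~3.1]{BFH97}, applied to a
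free subgroup of finite index, shows that $Y_t=Y$ as soon as $t$
exceeds a fixed multiple of the longest edge length of $R$.

\begin{lem}[Coning]\label{lem:cone}
For each $k\ge0$ there is an exponent $q$ with the following property.
Let $R$ be a source and $N\ge2$.  If $z$ is a reduced $k$-cycle in $K$
whose vertices satisfy $\nu(R,\cdot)\le N$, then $z=\partial c$, where
$\|c\|\le N^q\|z\|$ and the vertices of $c$ satisfy
$\nu(R,\cdot)\le N^q$.  A loop of length $\ell$ with such vertices
bounds a disc of area at most $N^q\ell$.
\end{lem}

\begin{proof}
Let $\Delta=(Y^0<\cdots<Y^p)$ be a simplex in the support of $z$, where
$Y^0$ is the most collapsed tree.  Let $d_i$ be the pullback of
$d_{Y^i}$ to $Y^p$.  We regard the point of $\Delta$ with barycentric
coordinates $s$ as the tree $Y(s)$ with metric $d=\sum s_id_i$.  Fix an
integer $t_1=O(N)$ such that $Y(s)_{t_1}=Y(s)$ throughout the support
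of $z$.  Subdivide $\Delta\times[0,t_1]$ by all the hyperplanes
\[
\sum m_is_i=\varepsilon t\ ,\qquad m_i\in\Z,\quad
|m_i|\le 3\kappa(t_1+1),\quad\varepsilon\in\{0,1,2\}\ .
\]
These subdivisions agree on common faces, and the number of cells is
polynomial in $N$.

We claim that the $G$-tree underlying $Y(s)_t$ is constant on each open
cell.  The $G$-tree underlying $Y(s)$ is constant there.  Mark the
points of $Y(s)$ that are at distance exactly $t$ from some vertex.  On
an edge $[e,e']$, a vertex $v$ on the side of $e$ can only contribute
the point at distance $t-d(v,e)$ from $e$.  Since $d\ge d_0$, only
vertices with $d_0(v,e)\le t_1$ matter, and for these
$d_i(v,e)\le\kappa(t_1+1)$.  So the hyperplanes above decide which
marks occur on each edge and in what order.  For two points of one open
cell there is therefore an equivariant homeomorphism between the two
metric trees that preserves the vertices and, for every point $y$ and
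vertex $v$, the truth of the inequality $d(y,v)\le t$.  As $f$ is
injective on edges, this homeomorphism lifts to $R$.  Now
$y\sim_t y'$ holds exactly when $f(y)=f(y')$ and $d(f(y),f(v))\le t$
for all vertices $v\in[y,y']$.  So the lift carries one equivalence
relation to the other, which proves the claim.

The same description shows that $R\to Y(s)_t$ becomes simplicial once
$R$ is subdivided at the preimages of the vertices and the marks.  An
edge of $R$ crosses at most $N$ edges of $Y(s)$.  Each of these carries
polynomially many marks, because a mark is determined by the integers
$d_i(v,e)$.  Thus the size of $Y(s)_t$ is polynomial in $N$.

By Theorem~\ref{thm:skora}, the tree assigned to a face of a cell is a
collapse of the tree assigned to the cell.  We therefore obtain a
simplicial map to $K$ from the barycentric subdivision of our
subdivision of $\mathrm{supp}(z)\times[0,t_1]$.  It is constant at
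$t=0$, and at $t=t_1$ it is a simplicial approximation to the identity.
The image of $z\times[0,t_1]$ is, up to sign, the required chain.
Applied to a loop, the same construction gives the required disc.
\end{proof}

A $k$-cycle of volume $\ell$ can have diameter comparable to $\ell$, so
coning alone gives only the bound $\exp(\ell)$.  The next lemma
improves this.  It is a discrete form of the argument in \cite{Pa20}.
We regard the oriented chains on $K$ as chains on the full simplex
spanned by the vertices of $K$.

\begin{lem}[Filling radius]\label{lem:radius}
Let $k\ge1$, and let $z$ be a $k$-cycle in $K$ with $\|z\|\le\ell$.
Put $m=\lfloor\ell^{1/k}\rfloor+1$.  In the full simplex, $z$ bounds a
chain of norm at most $(k+2)!\,\ell$ whose simplices have diameter at
most $4km+6$ in $K$.
\end{lem}

\begin{proof}
Let $X_0$ be the set of $k$-simplices in the support of $z$.  We
consider partitions of their vertices into parts of diameter at most
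$2km+2$.  A partition \emph{cuts} a simplex if no part contains it.
For $j=1,\ldots,k$ in turn, choose a partition $\mathcal P_j$ that cuts
as few simplices of $X_{j-1}$ as possible, and let $X_j\subset X_{j-1}$
be the set of those it cuts.

Fix a vertex $v$, and let $n_j(r)$ count the simplices of $X_j$ that
lie in the ball of radius $r$ about $v$.  For $r\le km+1$ we may alter
$\mathcal P_j$ by making this ball a part and removing its vertices
from the other parts.  This repairs $n_j(r)$ cuts.  A newly cut simplex
has vertices both inside and outside the ball, so minimality gives
\[
n_j(r)\le n_{j-1}(r+1)-n_{j-1}(r)\ .
\]
Summing over $m$ consecutive radii gives $m\,n_j(r)\le n_{j-1}(r+m)$.
Hence $n_k(1)\le\ell/m^k<1$.  As $v$ was arbitrary, $X_k$ is empty.

So each face $\sigma$ of a simplex of $X_0$ lies in a part of some
$\mathcal P_j$.  Let $j(\sigma)$ be the least such $j$.  Pick one
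vertex in every part, and let $g(\sigma)$ be the vertex picked in the
part of $\mathcal P_{j(\sigma)}$ that contains $\sigma$.  In a flag
$\sigma_0\subset\cdots\subset\sigma_k$, two terms have the same value
of $j$, and since both contain $\sigma_0$ they have the same value of
$g$.  Thus $g$ sends the barycentric subdivision of $z$ to zero.  On
the other hand, a map $g_0$ that picks a vertex of each $\sigma$ sends
this subdivision to $z$.  The standard prism homotopy between $g_0$ and
$g$ provides the chain.
\end{proof}

\begin{prop}\label{prop:upper}
Let $G=G_1\ast\cdots\ast G_n\ast F_r$, where $n\ge1$ and the $G_i$ are
finite.  Then $\FV^{k+1}_{\Out(G)}(\ell)\preceq\exp(\ell^{1/k})$ for
all $k\ge1$, and the Dehn function of $\Out(G)$ is at most exponential.
\end{prop}

\begin{proof}
Every vertex of $K$ is within a bounded distance of a source.  The
statement about loops thus follows from \eqref{eq:size} and
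Lemma~\ref{lem:cone}.

Let $z=\partial c_0$ as in Lemma~\ref{lem:radius}, and put
$\rho=4km+6$.  We define a chain map $\Theta$ from the simplices of
diameter at most $\rho$ and dimension at most $k+1$ to chains on $K$.
It is the identity on simplices of $K$.  For any other simplex
$\sigma$, choose a source $R_\sigma$ close to a vertex of $\sigma$, and
let $\Theta(\sigma)$ be the filling of $\Theta(\partial\sigma)$ given
by Lemma~\ref{lem:cone}.

The sources chosen for the faces of $\sigma$ are within distance
$O(\rho)$ of $R_\sigma$.  By \eqref{eq:size} and induction on
dimension, the norm of $\Theta(\sigma)$ and the sizes of its vertices
relative to $R_\sigma$ are at most $\exp(C\rho)$, where $C$ depends
only on $G$ and $k$.  So $\Theta(c_0)$ fills $z$ and has norm at most
$(k+2)!\,\ell\exp(C\rho)$.
\end{proof}

\section{Proofs and Examples}\label{sec:main}

We first construct the cycles.  Again $G=G_1\ast\cdots\ast G_n\ast F_r$
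with arbitrary finitely generated $G_i$.

\begin{defn}[Strings of blocks]
A \emph{string of $k$ blocks} is a decomposition of $G$ as a graph of
groups with trivial edge groups, of one of two shapes.
\begin{enumerate}
\item A segment whose vertex groups are, in order,
$H_0,Z_1,\ldots,Z_k,H_1$, where $H_0$ and $H_1$ are non-trivial.
\item A circle whose vertex groups are $Z_1,\ldots,Z_k,H_1$, where
$H_1$ may be trivial.
\end{enumerate}
The $Z_j$ are blocks.  The $H_i$ are free products of the remaining
factors and basis elements, except that in the second case one basis
element is used as the stable letter.  The two oriented edges leaving
the vertex of $Z_j$ are denoted $e_j^+$ and $e_j^-$.
\end{defn}

The fundamental groupoid of a string is generated by the vertex groups
and the edges.  For $u\in Z_j$, the \emph{twist} $\tau_j^\pm(u)$ is the
automorphism of this groupoid that replaces $e_j^\pm$ by
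$u^{-1}e_j^\pm$ and fixes the vertex groups and the other edges.  An
automorphism $\theta$ of $Z_j$ also acts on the groupoid, fixing the
edges and the other vertex groups.  Each $\tau_j^\pm$ is a
homomorphism, the two have commuting images, and
$\theta\tau_j^\pm(u)\theta^{-1}=\tau_j^\pm(\theta(u))$.  The
automorphisms belonging to different blocks commute.  We therefore
obtain a homomorphism
\[
P=P_1\times\cdots\times P_k\to\Sigma\Out(G),\qquad
P_j=(Z_j\times Z_j)\rtimes\langle\beta,\psi\rangle\ ,
\]
where $\beta$ and $\psi$ are as in Definition~\ref{def:long}, applied
to the block $Z_j$.

Let $\TT$ be the $G$-tree obtained from the Bass--Serre tree of the
string as follows.  The vertex of $Z_j$ is replaced by a copy of $T_0$,
with $e_j^+$ and $e_j^-$ attached at $v_A$.  The vertex of $H_i$ is
replaced by any tree for its free product decomposition.  Choose a
cyclically reduced loop $h_j^\pm$ based at the vertex of $Z_j$ that
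begins with $e_j^\pm$.  These are escaping elements for $Z_j$, so
Corollary~\ref{cor:slow} provides functions $F_j^\pm$ on
$\Sigma\Out(G)$.

\begin{lem}\label{lem:values}
Let $\Phi$ be the image of an element of $P$ whose $j$th coordinate is
$\tau_j^+(w^+)\tau_j^-(w^-)\theta$, with
$\theta\in\langle\beta,\psi\rangle$.  Then
$F_j^\pm(\Phi)=f^\pm(w^\pm v_A)$.
\end{lem}

\begin{proof}
Represent $\Phi$ by the induced automorphism of the fundamental group
based at the vertex of $Z_j$.  Its inverse acts on $Z_j$ as
$\theta^{-1}$.  So the minimal subtree of $Z_j$ in $\Phi\TT$ is the
copy of $T_0$, with the action twisted by $\theta^{-1}$.  The powers of
$\Phi^{-1}(h_j^\pm)$ are reduced loops beginning with
$\theta^{-1}(w^\pm)e_j^\pm$.  The attracting ray therefore leaves $T_0$
at the point $\theta^{-1}(w^\pm)v_A$.  Since $\theta$ preserves $A$,
the stabilizer of this point for the twisted action is
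$w^\pm A(w^\pm)^{-1}$.  In a tripod tree, a natural edge contains only
one element of $V$.  Hence $\Near(\Phi\TT,h_j^\pm)=\{w^\pm v_A\}$.
\end{proof}

\begin{prop}\label{prop:lower}
Suppose that $G$ has a string of $k$ blocks.  Let $\Gamma$ be a group
of type $\FP_{k+1}$, and let $\Gamma\to\Sigma\Out(G)$ be a homomorphism
through which $P\to\Sigma\Out(G)$ factors.  Then
$\FV^{k+1}_\Gamma(\ell)\succeq\exp(\ell^{1/k})$.  If $k=1$ and $\Gamma$
is finitely presented, then its Dehn function is at least exponential.
\end{prop}

\begin{proof}
Let $B_*$ be the standard resolution of $\Gamma$, whose $i$-simplices
are the tuples $(g_0,\ldots,g_i)$.  We view the $F_j^\pm$ as functions
on $\Gamma$.  By Lemma~\ref{lem:insert} the lengths $M^\pm$ are the
same for all the blocks.

\emph{The cycle.}  In $P_j$ consider the words
\[
U^+=\psi^L\,\tau_j^+(x)\,\psi^{-L},\qquad
U^-=\beta\psi^L\,\tau_j^-(x)\,\psi^{-L}\beta^{-1}\ .
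\]
They represent the commuting elements $\tau_j^+(u^+)$ and
$\tau_j^-(u^-)$.  So the prefixes of $U^+U^-(U^+)^{-1}(U^-)^{-1}$ trace
a loop $\lambda_j$ of length $8L+8$.  By Lemma~\ref{lem:values}, the
pair $(F_j^+,F_j^-)$ changes only at the four twist letters, and it
takes in turn the values
\begin{equation}\label{eq:rect}
(0,0),\quad(M^+,0),\quad(M^+,M^-),\quad(0,M^-),\quad(0,0)\ .
\end{equation}
The torus $\lambda_1\times\cdots\times\lambda_k$ in $P$ is a union of
$(8L+8)^k$ cubes.  Divide each cube into the $k!$ oriented simplices
given by its monotone edge paths, and let $z\in B_k$ be the image of
the resulting cycle.  The simplices of $z$ lie in finitely many
$\Gamma$-orbits, and these orbits do not depend on $L$.

\emph{The cochain.}  Define
\[
\eta_j(g_0,g_1)=F_j^+(g_0)\big(F_j^-(g_1)-F_j^-(g_0)\big),\qquad
\eta=\eta_1\cup\cdots\cup\eta_k\ .
\]
By \eqref{eq:rect} we have $\langle\eta_j,\lambda_j\rangle=M^+M^-$.  On
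the torus, $F_j^\pm$ depends only on the $j$th coordinate.  So in each
cube, $\eta$ vanishes on every simplex except the one that uses the
directions $1,\ldots,k$ in order.  It follows that
\begin{equation}\label{eq:pair}
\langle\eta,z\rangle=(M^+M^-)^k\ .
\end{equation}
On the other hand, $|\eta_j|\le M^+M^-$ everywhere, and
\[
\delta\eta_j(g_0,g_1,g_2)=
\big(F_j^+(g_1)-F_j^+(g_0)\big)\big(F_j^-(g_2)-F_j^-(g_1)\big)\ .
\]
On any finite set of orbits of $(k+1)$-simplices,
Corollary~\ref{cor:slow} bounds one of these two factors by a constant
$D$ independent of $L$.  The other factor is at most $M^-$.  On those
orbits the Leibniz rule gives
\begin{equation}\label{eq:cob}
|\delta\eta|\le kD\,M^-(M^+M^-)^{k-1}\ .
\end{equation}

\emph{The estimate.}  Let $C_*$ be a resolution defining
$\FV^{k+1}_\Gamma$.  Choose equivariant augmentation-preserving chain
maps $\mu\colon C_*\to B_*$ and $\mu'\colon B_*\to C_*$, and an
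equivariant homotopy $H$ with $1-\mu\mu'=\partial H+H\partial$.  Then
$\mu'(z)$ is a cycle of norm $O(L^k)$.  Suppose that
$\partial c=\mu'(z)$.  Then
\[
z=\partial\big(\mu(c)+Hz\big)\ .
\]
The chain $\mu(c)+Hz$ has norm $O(\|c\|+L^k)$, and its simplices lie in
a finite set of orbits that depends on neither $L$ nor $c$.  Pairing
with $\eta$, and using \eqref{eq:pair} and \eqref{eq:cob}, gives
\[
2^L\le M^+=O(\|c\|+L^k)\ .
\]
So there are cycles of norm $O(L^k)$ whose fillings have norm
exponential in $L$, which is the first claim.

For the second, let $C_*$ extend the chain complex of a Cayley
$2$-complex, and define $\mu'$ on $1$-simplices by edge paths.  Then
$\mu'(z)$ is carried by a single loop of length $O(L)$.  A van Kampen
diagram for this loop gives a chain $c$ whose norm is at most the area
of the diagram.
\end{proof}

The main theorems now follow by choosing strings.

\begin{proof}[Proof of Theorem~\ref{main:wh}]
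In case (2), use the segment with $H_0=G_1$, with $k$ blocks formed
from the next $3k$ factors, and with $H_1$ the product of the rest.
Base the fundamental group at the vertex of $H_0$.  Then
$\tau_j^+(u)$, the twist on the edge leading away from $H_0$,
conjugates the factors beyond $Z_j$ by $u^{-1}$.  The twist
$\tau_j^-(u)$ conjugates $Z_j$ and the factors beyond it by $u$.  These
automorphisms, as well as $\beta$ and $\psi$, lie in $\Wh(G)$, so
Proposition~\ref{prop:lower} applies.

In case (1), put $\hat G=\Z_2\ast G$.  Extending automorphisms by the
identity on $\Z_2$ maps $\Gamma$ to $\Sigma\Out(\hat G)$.  Use the same
string for $\hat G$, with $H_0=\Z_2$.  The automorphisms just listed
fix $H_0$ and restrict to elements of $\Wh(G)$.  So $P$ lifts to
$\Gamma$, and the proposition applies again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:finite}]
The lower bounds are contained in Theorem~\ref{main:wh}, and the upper
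bounds for $\Out(G)$ in Proposition~\ref{prop:upper}.  For $\Aut(G)$,
let $\hat G=\langle x_0\rangle\ast G$ with $x_0$ of order two, and let
$\Aut(\hat G,x_0)$ be the group of automorphisms that fix $x_0$.  This
group maps to $\Out(\hat G)$ with kernel of order two.  The image has
finite index, since $\hat G$ has finitely many conjugacy classes of
involutions.  Moreover, killing $x_0$ defines a retraction
$\Aut(\hat G,x_0)\to\Aut(G)$.  So the upper bounds for $\Out(\hat G)$
pass to $\Aut(G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:free}]
Suppose that $n\ge2k+1$.  For $\Out(F_n)$, apply
Proposition~\ref{prop:lower} to the circle with $k$ blocks of rank two
and $H_1=F_{n-2k-1}$.  For $\Aut(F_n)$, apply it to
$\hat G=\Z_2\ast F_n$ and the segment with $H_0=\Z_2$, $k$ blocks of
rank two and $H_1=F_{n-2k}$.  As before, $P$ lifts to $\Aut(F_n)$.
This gives the lower bounds.

The upper bound for $\Aut(F_n)$ follows from
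Proposition~\ref{prop:upper} and the retraction in the previous proof.
For $\Out(F_n)$ we may assume that $n\ge2$, and it suffices to show
that $K(F_n)$ is a simplicial retract of $K(\hat G)$.  Let $x_1,x_2$ be
two basis elements.  In an $F_n$-tree $Y$, the rays from the axis of
$x_1$ to the attracting end of $x_2$ leave that axis at a vertex
$p(Y)$.  Placing the group $\Z_2$ at this vertex turns $Y$ into a
$\hat G$-tree.  As in Lemma~\ref{lem:collapse}, the vertex $p(Y)$ is
respected by collapses, so this defines a simplicial map
$K(F_n)\to K(\hat G)$.  Passing to the minimal subtree of $F_n$ defines
a simplicial map $K(\hat G)\to K(F_n)$, and the composite is the
identity on $K(F_n)$.
\end{proof}

\begin{exmp}[The factors are all infinite cyclic]
Here $\Wh(G)$ is the pure symmetric automorphism group $\psig_n$, and
the loop braid group lies between $\psig_n$ and $\Sigma\Aut(G)$.  For
$G=F(a,b,c,d)$ the difficult loop is easy to write down.  Take
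$Z=\langle a,b,c\rangle$.  The loop expresses the fact that the
automorphism conjugating $d$ by $(u^+)^{-1}$ commutes with the inner
automorphism given by $u^-$.  Both are words of length $O(L)$ in the
generators, yet every diagram for their commutator has area at least a
constant times $2^L$.  In particular, for $n\ge4$ the groups $\psig_n$
and $F_n^{\,n-1}$ are not quasi-isometric, although both have Euler
characteristic $(1-n)^{n-1}$.
\end{exmp}

\begin{exmp}[The factors all have order two]
The group $\Aut(W_3)\cong\Aut(F_2)$ is a CAT(0) group \cite{PRW10}, and
$\Aut(W_n)$ is virtually cyclic for $n\le2$.  So
Theorem~\ref{main:finite} shows that $\Aut(W_n)$ is a CAT(0) group if
and only if $n\le3$.  In particular, for $k=1$ the hypothesis $n\ge4$
in Theorem~\ref{main:wh}(1) cannot be weakened.  The theorem also shows
that $\Out(W_n)$ is neither CAT(0) nor automatic for $n\ge5$.
\end{exmp}

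\section{Palindromic automorphisms}\label{sec:pal}

The \emph{palindromic automorphism group} $\Pi A(F_n)$, introduced by
Collins \cite{Co95}, consists of the automorphisms that send every
element of a fixed basis to a palindrome.  It contains the pure and
elementary palindromic automorphism groups $P\Pi A(F_n)$ and
$E\Pi A(F_n)$ as subgroups of finite index.  By
\cite[Lemma~6.1]{JMM07}, it is isomorphic to the group
$\Aut(W_{n+1},x_0)$ of automorphisms that fix one of the standard
generators.  As we saw in the proof of Theorem~\ref{main:finite}, that
group is quasi-isometric to $\Out(W_{n+1})$.

\begin{cor}
Let $\Gamma$ be $\Pi A(F_n)$, $P\Pi A(F_n)$ or $E\Pi A(F_n)$.  If
$n\ge3k+1$, then $\FV^{k+1}_\Gamma(\ell)\simeq\exp(\ell^{1/k})$.  For
$n\ge4$ the Dehn function of $\Gamma$ is exponential, and $\Gamma$ is
neither CAT(0) nor automatic.
\end{cor}

\begin{rem}
Some cases are left open.  We have not determined the Dehn functions of
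the two-dimensional groups $\Pi A(F_3)$, $\Out(W_4)$ and $\psig_3$.
For $\psig_n$ we prove only lower bounds, since the stabilizers in the
spine are then infinite.  Outside the ranges $n\ge3k+1$, $n\ge3k+2$ and
$n\ge2k+1$ of Theorems~\ref{main:finite} and~\ref{main:free} we prove
only upper bounds, and it would be good to know in which dimensions the
filling functions become polynomial.
\end{rem}

\end{document}
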